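\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.6cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{scal}{Scalar problem}
\newtheorem*{rhp}{Basic RH problem}
\theoremstyle{definition}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}
\title{Dispersive Shock Waves, Exponentially Small Tails and the Threshold of Universality for the Focusing Nonlinear Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
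\maketitle

\begin{abstract}
We study the focusing nonlinear Schr\"odinger equation with initial data that approach two finite-gap backgrounds of arbitrary genera, the right one possibly zero, at exponential rates $\kappa_\pm\in[0,\infty]$. For almost every such datum we find the long-time weak limit of the intensity $|q|^2$ in the whole half-plane $t>0$. The limit is self-similar and depends only on the two spectral curves and the two rates. It is given by a Dirichlet extremal problem on those parts of the curves where the Jost solutions are analytic. For the step problem there is a finite critical rate. Above it one sees the profile of the usual dispersive shock wave, and below it a different wave is formed. The critical rate is positive for every linearly unstable background. Thus the familiar asymptotic picture fails for almost every Schwartz perturbation, and even for exponentially small ones. For a plane wave of amplitude $B$ and a rate $\kappa<(5\sqrt5-11)^{1/2}B$, the disturbed region spreads with an explicit speed larger than the classical $4\sqrt2B$.
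\end{abstract}

\tableofcontents

\section{Introduction}

The focusing nonlinear Schr\"odinger equation with non-decaying data is the basic model of modulation instability and of dispersive shock waves (DSW) in unstable media. The Riemann--Hilbert (RH) method has given its long-time asymptotics for a step between a plane wave and zero \cite{BKS}, for a localized perturbation of a plane wave \cite{BM}, and for a step between two plane waves \cite{BV,BLS}. Kotlyarov and Minakov \cite{KM} took a finite-gap background of arbitrary genus on the left and zero on the right. They described the asymptotic solitons at the leading edge and left the interior of the wave open. Recent work includes scattering theory on elliptic backgrounds \cite{GJZZ} and Painlev\'e regions on finite-gap backgrounds \cite{MF}.

These works suggest that the wave is universal, in the sense that its profile is fixed by the backgrounds. In \cite{BKS,BM,BV,BLS,KM}, however, the data are pure steps, or reach the backgrounds outside a compact set, or reach them at a fast exponential rate. This restriction is usually regarded as technical; see \cite[Section 1.4]{BLS}. But the backgrounds are unstable, and a tail $\ee^{-\kappa|x|}$ at a distance of order $t$ has time to grow. Linear theory predicts that such a tail can drive a faster front \cite{vS}. It does not say what lies behind that front, or whether a limit profile exists at all. We answer these questions for all rates, all genera and all rays.

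We consider the Cauchy problem
\begin{gather}
\ii q_t+q_{xx}+2|q|^2q=0,\qquad x\in\R,\ t>0,\label{nls}\\
q(x,0)=q_0(x)=q_*(x)+\sum_{j\in\mathbb Z}\varepsilon_jg_j\varphi(x-j).\label{ic}
\end{gather}
The backgrounds $q_\pm(x)$ are finite-gap potentials with nonsingular spectral curves; we also allow $q_+\equiv0$. Fix $\kappa_\pm\in[0,\infty]$. We assume the following.
\begin{itemize}
\item $q_*$ is any smooth function such that, as $x\to\pm\infty$, the difference $q_*-q_\pm$ and its derivatives are $O(|x|^{-n})$ for every $n$ and $O(\ee^{-\kappa|x|})$ for every $\kappa<\kappa_\pm$.
\item $\varphi\in C_0^\infty(0,1)$ is nonnegative and not identically zero.
\item $\varepsilon_j>0$, $\varepsilon_j=O(|j|^{-n})$ for every $n$, and $-|j|^{-1}\ln\varepsilon_j\to\kappa_\pm$ as $j\to\pm\infty$.
\item The $g_j$ are independent random points of the closed unit disc with uniformly bounded densities.
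\end{itemize}
The rate $0$ corresponds to Schwartz perturbations. No assumption is made on the discrete spectrum or on spectral singularities.

Equation \eqref{nls} is the compatibility condition of the Lax pair
\begin{gather}
\Phi_x+\ii k\sigma_3\Phi=Q\Phi,\qquad Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix},\label{xeq}\\
\Phi_t+2\ii k^2\sigma_3\Phi=\bigl(2kQ-\ii(Q^2+Q_x)\sigma_3\bigr)\Phi.\label{teq}
\end{gather}
As in \cite{KM}, by the solution we mean the global smooth solution given by the RH problem (Section \ref{sec:rh}). We write $T(x,t,k)$ for the matrix solution of \eqref{xeq}--\eqref{teq} with $T(0,0,k)=I$, and $\theta=kx+2k^2t$.

Let $Y_\pm$ be the part of the spectral curve of $q_\pm$ that lies over $\Im k\ge0$. Let $\lambda$ be the imaginary part of the quasi-momentum on it (Section \ref{sec:bg}). On the disjoint union $Y=Y_-\sqcup Y_+$ we put
\[
\eta=\lambda+\tfrac12\kappa_\pm\ \text{ on }Y_\pm,\qquad X=\{P\in Y:\ \Im k(P)>0,\ \eta(P)>0\}.
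\]
If $q_+\equiv0$, then $Y_+$ is the half-plane itself, and on it $\lambda=\Im k$ and $\eta=\infty$. Above a large $k$ we call \emph{principal} the point $P_\pm(k)\in Y_\pm$ on the sheet where $\lambda\sim\Im k$.

\begin{scal}
Given $x\in\R$ and $t>0$, find a continuous function $d:Y\to[0,\infty)$ such that
\begin{enumerate}[\rm(i)]
\item $d=0$ outside $X$, and above each $k$ there is at most one point where $d>0$;
\item $d$ is harmonic where it is positive, and $D-2d$ is subharmonic on $X$, where $D(k)$ is the sum of the values of $d$ above $k$;
\item for large $|k|$, $d$ vanishes at the non-principal points, and $d(P_-)-d(P_+)+\Im\theta\to0$ as $k\to\infty$.
\end{enumerate}
\end{scal}

For large $|k|$ the function $d(P_-)-d(P_+)$ equals $D-2d$ at $P_+$ and $2d-D$ at $P_-$. It is therefore harmonic, and it vanishes on $\R$. So a real number $\cM(x,t)$ is defined by
\begin{equation}\label{M}
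d(P_-)-d(P_+)+\Im\theta=\frac{\cM(x,t)}2\,\frac{\Im k}{|k|^2}+O(|k|^{-2}).
\end{equation}
Our main result is the following.

\begin{thm}\label{t1}
The scalar problem has a unique solution. The derivative $\cI=\partial_x\cM$ depends only on $\xi=x/t$, and with probability one
\[
|q(Nx,Nt)|^2\longrightarrow\cI(x/t),\qquad N\to\infty,
\]
in the sense of distributions on the half-plane $t>0$. Moreover, for each $(x,t)$, with probability one $N^{-1}\ln\|T(Nx,Nt,k)\|\to D(k)$ in $L^1_{\rm loc}(\C_+)$ as $N\to\infty$ through the integers.
\end{thm}

The second theorem shows how the limit depends on the rates. Call a continuous function $e\ge0$ on $Y$ \emph{admissible} if it satisfies (i) and (iii) and belongs to $H^1$ on bounded sets. Let $\beta_e(k)$ be the sum of its values above $k$ on $Y_-$ minus the same sum on $Y_+$. Put
\[
\cE(e)=\iint_{\C_+}|\nabla(\beta_e+\Im\theta)|^2,\qquad \cE_\kappa(x,t)=\inf_e\cE(e),\qquad\kappa=(\kappa_-,\kappa_+).
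\]
The index $\infty$ refers to $\kappa_-=\kappa_+=\infty$. The \emph{critical rates} are
\[
\kappa_c^\pm(\xi)=\sup\bigl(\{0\}\cup\{-2\lambda(P):\ P\in Y_\pm,\ d_\infty(P)>0\}\bigr).
\]

\begin{thm}\label{t2}
\begin{enumerate}[\rm(a)]
\item The solution $d$ is the unique minimizer of $\cE$. The function $\cI$ is locally bounded, and $\partial_x^2\cE_\kappa=\pi\cI$.
\item $\cE_\kappa(x,t)\ge\cE_\infty(x,t)$, with equality if and only if $\kappa_\pm\ge\kappa_c^\pm(x/t)$ for both signs. The functions $\kappa_c^\pm$ are bounded.
\item Let $q_+\equiv0$ and $\kappa_*=\sup_\xi\kappa_c^-(\xi)$. Then $\cI_\kappa=\cI_\infty$ if and only if $\kappa_-\ge\kappa_*$. If $q_-$ is linearly unstable, then $\kappa_*>0$.
\end{enumerate}
\end{thm}

For a plane wave the threshold is explicit in the sector $\xi<-4\sqrt2B$. This is the sector where the solutions studied in \cite{BKS,BM} tend to a plane wave.

\begin{thm}\label{t3}
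Let $q_-\equiv B>0$ and let $q_+$ be a constant, possibly zero. For $\xi=-2s<-4\sqrt2B$ we have $\kappa_c^+(\xi)=0$ and
\begin{equation}\label{kc}
\kappa_c^-(\xi)=2\max_{0\le a\le a_-}\Bigl(\frac{B^2a}{s-2a}-a^2\Bigr)^{1/2},\qquad a_\pm=\frac{s\pm\sqrt{s^2-8B^2}}4 .
\end{equation}
This function increases from $0$ to $\kappa_0=(5\sqrt5-11)^{1/2}B\approx0.425B$.
\begin{itemize}
\item If $0<\kappa_-<\kappa_0$, define $V>4\sqrt2B$ by $\kappa_c^-(-V)=\kappa_-$. Then $\cI=B^2$ for $\xi<-V$, but $\cI\not\equiv B^2$ on every interval $(-V,-V+\epsilon)$. As $\kappa_-\to0$, $V\sim2B^2/\kappa_-$.
\item If $\kappa_-=0$ and $q_+\equiv0$, then $\cI=B^2$ for $\xi<0$ and $\cI=0$ for $\xi>0$.
\end{itemize}
\end{thm}

\begin{rems}
1. Since $q_*$ is arbitrary, Theorem \ref{t1} holds for almost every datum with the given decay, in the sense of prevalence \cite{HSY}.

2. If $q_+\equiv0$ and $\kappa_-=\infty$, the proof uses no randomness. Hence $\cI_\infty$ is the profile of the DSW generated by any smooth step that equals the backgrounds outside a compact set. We include this case for comparison; our subject is the case of finite rates.

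3. The theorems describe a weak limit, in the spirit of Lax and Levermore \cite{LL}. They do not give the individual oscillations, and so they do not address the matching of neighbouring sectors asked about in \cite{KM}.
\end{rems}

The method of steepest descent is not available here, because the contour it requires would leave the domain of analyticity of the scattering data. Instead we pass to the limit in the subharmonic functions $N^{-1}\ln|Tf|$, where $f$ runs over the Jost solutions. Inside $X$ the limit is controlled by the potential-theoretic second main theorem of Eremenko and Sodin \cite{ES,EFS}. The main new step concerns the boundary of $X$. There we compare two solutions whose data differ in a single coefficient $g_j$ with $|j|$ of order $t$. This is modelled on the classical proof that a Pad\'e approximant is unique.

Related extremal problems for \eqref{nls} appear in \cite{KR,BT}, and sensitivity to analyticity was observed in the semiclassical limit in \cite{CM}. Conditions (i) and (ii) are those of the segregation problem in \cite{CTV}, and our uniqueness argument is of the kind used in \cite{WZ}. The iteration in Section \ref{sec:inf} follows an idea of Gromov and Schoen \cite{GS}.

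\section{The finite-gap backgrounds}\label{sec:bg}

The spectral curve of a background is $w^2=\prod_{j=0}^n(k-E_j)(k-\bar E_j)$, with distinct $E_j\in\C_+$. Let $P\mapsto P^*$ interchange the sheets. There are unique functions $\lambda$ and $\tilde\lambda$ that are harmonic on the finite part of the curve, odd under $P\mapsto P^*$, and such that $\lambda\mp\Im k$ and $\tilde\lambda\mp\Im2k^2$ are bounded at the two infinite points. They are the imaginary parts of the quasi-momentum and the quasi-energy, and they vanish above $\R$.

The non-real spectrum $\Sigma=\{k\in\C_+:\lambda=0\}$ is a bounded union of finitely many analytic arcs. The background is called \emph{linearly unstable} if $\tilde\lambda$ does not vanish identically above $\Sigma$. By the maximum principle, the set $\{\lambda>0\}\cap Y_\pm$ is connected. Let $X'_\pm$ be the component of $X\cap Y_\pm$ that contains it. Put $X'=X'_-\cup X'_+$, and let $X^\circ$ be $X'$ without the branch points.

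We use the following properties of the Baker--Akhiezer function; see \cite{BBEIM,KS} and \cite[Section 2]{KM}. Away from the branch points, equation \eqref{xeq} with the background potential has a solution $\psi(x,P)$, holomorphic in $P$, such that
\begin{equation}\label{floq}
|\psi(x,P)|\asymp\ee^{\lambda(P)x}
\end{equation}
uniformly in $x\in\R$ and locally uniformly in $P$. The solutions $\psi(x,P)$ and $\psi(x,P^*)$ are independent. For large $k$ they form, after normalization, a matrix $I+O(1/k)$ times a diagonal exponential.

\section{Eigenfunctions}

By a \emph{realization} we mean any sequence $(g_j)$ with $|g_j|\le1$. All constants below are independent of the realization.

\begin{prop}\label{p1}
For $P\in X^\circ\cap Y_\pm$, equation \eqref{xeq} with $q=q_0$ has a solution $f(x,P)$ with the following properties.
\begin{enumerate}[\rm(i)]
\item It is holomorphic in $P$ and depends only on the values of $q_0$ for $\pm x\ge0$. On that half-line $|f(x,P)|\asymp\ee^{-\lambda(P)|x|}$, locally uniformly in $P$.
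\item If $P$ and $P^*$ both lie in $X^\circ$, then $f(x,P)$ and $f(x,P^*)$ are independent.
\item There is $R$ such that, for $|k|\ge R$ and $\Im k\ge0$, the ratios $\rho_-=(f_2/f_1)(x,P_-)$ and $\rho_+=(f_1/f_2)(x,P_+)$ are $O(1/k)$, uniformly on the respective half-lines. They are smooth up to the real axis. On that axis $\rho_++\bar\rho_-$ and its $k$-derivatives decrease faster than any power of $k$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the left side. Let $T_-(x,y)$ be the transfer matrix of $q_-$, and solve
\[
f(x)=\psi(x,P)+\int_{-\infty}^xT_-(x,y)\,(Q_0-Q_-)(y)\,f(y)\,\dd y,
\]
where $Q_0$ and $Q_-$ are built from $q_0$ and $q_-$. By \eqref{floq}, the kernel of the equation for $\ee^{-\lambda x}f$ is at most $C\ee^{(|\lambda|-\lambda)|y|}|q_0-q_-|(y)$ when $x\le0$. This is integrable if $\lambda>-\kappa_-/2$, and also if $\lambda\ge0$. So the Neumann series converges and $\ee^{-\lambda x}(f-\psi)\to0$ as $x\to-\infty$. This gives (i) and (ii). On the right side we start from $\psi(x,P^*)$, or from $\ee^{\ii kx}(0,1)^{\top}$ if $q_+\equiv0$.

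The usual integrations by parts give $\rho_\pm=O(1/k)$, together with differentiable asymptotic series in $1/k$. For real $k$, both $\rho_-$ and $-\bar\rho_+$ solve the Riccati equation $\rho_x=2\ii k\rho-\bar q_0-q_0\rho^2$. This equation has only one formal solution $\sum_{n\ge1}c_n(x)k^{-n}$, so the two series coincide.
\end{proof}

We write $f(P)=f(0,P)$. The quantity $[f,f']=|\det(f,f')|/(|f|\,|f'|)$ is a metric on the projective line. The next lemma measures the effect of one coefficient.

\begin{lem}\label{l1}
Replace $g_j$ by $g_j'\ne g_j$, where $j<0$, and let $f'$ be the new Jost solution. Then the functions
\[
\ln[f(P),f'(P)]-\ln\bigl(\varepsilon_j|g_j'-g_j|\bigr)+2\lambda(P)|j|
\]
are bounded in $L^1_{\rm loc}(X^\circ\cap Y_-)$, uniformly in $j$, $g_j'$ and the realization. The same holds on $X^\circ\cap Y_+$ for $j\ge0$, if $q_+\not\equiv0$.
\end{lem}

\begin{proof}
Let $\alpha=g_j'-g_j$. We have $f=f'$ for $x\le j$. Differentiating the Wronskian in $x$ gives
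\[
W(P):=\det(f(P),f'(P))=-\varepsilon_j\int_j^{j+1}\varphi(y-j)\bigl(\bar\alpha f_1f_1'+\alpha f_2f_2'\bigr)(y,P)\,\dd y .
\]
By Proposition \ref{p1}(i), the subharmonic functions $\ln|W|-\ln(\varepsilon_j|\alpha|)+2\lambda|j|$ are locally uniformly bounded above.

Now take $P=P_-(\ii\tau)$ with $\tau$ large and fixed. By Proposition \ref{p1}(iii), on $[j,j+1]$ both $f$ and $f'$ have the form $f_1(j)\ee^{\tau(y-j)}\bigl((1,0)^\top+O(1/\tau)\bigr)$. Since $\varphi\ge0$, this gives $|W|\ge c\,\varepsilon_j|\alpha|\ee^{-2\lambda|j|}$. So our functions are bounded below at one point of a connected surface, and hence they are bounded in $L^1_{\rm loc}$. The right side is treated in the same way.
\end{proof}

\begin{lem}\label{l2}
With probability one, for almost every $k$ the vectors $f(P)$ at the points of $X^\circ$ above $k$ are pairwise independent.
\end{lem}

\begin{proof}
For two points on the same side this is Proposition \ref{p1}(ii). Take a disc in $\C_+$ with one sheet of $X^\circ$ above it from each side, and fix all coefficients except $g_{-1}$. By Lemma \ref{l1}, at most one value of $g_{-1}$ makes the left vector identically parallel to the right one. Countably many such discs suffice.
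\end{proof}

If $q_+\equiv0$, the conclusion of Lemma \ref{l2} holds for every realization. Indeed, the Wronskian of the left and right solutions is then holomorphic on the connected surface $X^\circ\cap Y_-$, and it is nonzero at large principal points.

\section{The Basic Riemann--Hilbert Problem}\label{sec:rh}

We use the formulation with a large circle, as in \cite{BiM}. Take $\rho_\pm$ at $x=0$ and put
\[
F(k)=(1-\rho_+\rho_-)^{-1/2}\begin{pmatrix}1&\rho_+\\ \rho_-&1\end{pmatrix},\qquad |k|>R,\ \Im k>0.
\]
Let $F(k)=(F(\bar k)^\dagger)^{-1}$ for $|k|>R$, $\Im k<0$, and let $F=I$ for $|k|<R$. The contour consists of the real rays $|k|\ge R$ and the two semicircles $|k|=R$, all oriented from left to right.

\begin{rhp}
Find a matrix $M(x,t,k)$ that is analytic off the contour, continuous up to it, tends to $I$ as $k\to\infty$, and satisfies
\[
M_-=M_+J,\qquad J=\ee^{-\ii\theta\sigma_3}F_+^{-1}F_-\,\ee^{\ii\theta\sigma_3}.
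\]
\end{rhp}

The jump is smooth on each arc and consistent at $\pm R$. By Proposition \ref{p1}(iii), $J-I$ decreases rapidly. It is positive definite on the real rays, and $J(\bar k)^\dagger=J(k)$ on the circle. Under these conditions the problem is uniquely solvable by Zhou's theorem \cite[Theorem 9.3]{Z}. The solution is smooth in $(x,t)$ and continuous in the realization (for the product topology). It has an expansion $M=I+M_1/k+\dots$ at infinity.

The usual Liouville argument (see \cite[Section 4]{KM}) shows that $q=2\ii(M_1)_{12}$ solves \eqref{nls}, and that the entire function
\begin{equation}\label{TM}
T=M\ee^{-\ii\theta\sigma_3}F^{-1}
\end{equation}
solves \eqref{xeq}--\eqref{teq}. We have $\det T=1$ and $T(0,0,k)=I$, and $T$ is unitary for real $k$. At $t=0$ the transfer matrix of $q_0$, multiplied by $F\ee^{\ii kx\sigma_3}$, solves the RH problem. Hence $q(x,0)=q_0(x)$.

Put $m(x,t)=\Re\bigl(2\ii(M_1)_{11}\bigr)$, and let $M^{(1)},M^{(2)}$ be the columns of $M$. Equation \eqref{xeq} and $\det M=1$ give
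\begin{equation}\label{mass}
\partial_xm=|q|^2,\qquad \lim_{y\to+\infty}y\ln|M^{(n)}(\ii y)|=(-1)^n\,\frac m2,\quad n=1,2 .
\end{equation}
The functions $\ln|M^{(n)}|$ are subharmonic and bounded above outside the circle. On the real rays they equal $\ln|F^{(n)}|=O(k^{-2})$. The Poisson inequality in $\{|k|>r,\ \Im k>0\}$, $r>R$, therefore yields
\begin{equation}\label{carl}
(-1)^nm\le\frac{4r}\pi\int_0^\pi\ln|M^{(n)}(r\ee^{\ii\vartheta})|\sin\vartheta\,\dd\vartheta+C .
\end{equation}

From now on, $T_N$ and $M_N$ denote $T$ and $M$ at $(Nx,Nt)$, while $\theta$ is evaluated at $(x,t)$.

\begin{lem}\label{l3}
For $(x,t)$ in a bounded set, $N\ge1$ and $\Im k>0$,
\[
\ln\|T_N(k)\|\le CN\Im k\quad(|k|\le2R),\qquad
\ln\|M_N(k)\|\le CN\frac{\Im k}{|k|^2}+C\quad(|k|\ge2R).
\]
Moreover, $|m(Nx,Nt)|\le CN$.
\end{lem}

\begin{proof}
Let $A(r)$ be the maximum of $\ln\|T_N\|$ on the upper semicircle of radius $r$. This function is subharmonic and vanishes on $\R$. So $A(R)\le cA(3R)$ with an absolute constant $c<1$.

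On the real rays $\|M_N\|=\|F\|\le C$. The maximum principle for $\ln\|M_N\|$ outside the circle, together with \eqref{TM}, gives $A(3R)\le A(R)+CN$. Hence $A(R)\le A(3R)\le CN$. The first two bounds follow by estimating the harmonic measure of the semicircles. The last one follows from \eqref{carl}.
\end{proof}

\section{Long-time asymptotics}

In this section $(x,t)$ is fixed, $t>0$, and $N$ is an integer until the last paragraph.

\subsection{Four facts on subharmonic functions}

\begin{enumerate}[(S1)]
\item A locally uniformly bounded sequence of subharmonic functions has a subsequence that converges in $L^1_{\rm loc}$ and almost everywhere to a subharmonic function $w$. Its upper limit is at most $w$ at every point.

\item Every point is a Lebesgue point of a locally bounded subharmonic function. So an identity or non-strict inequality between continuous expressions in finitely many such functions holds everywhere if it holds almost everywhere. Closed countable sets are removable for such functions.

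\item (Eremenko--Sodin \cite{ES}, Eremenko--Fuglede--Sodin \cite{EFS}.) Let $w_1,\dots,w_n$, $n\ge2$, be locally bounded subharmonic functions in a plane domain. Suppose that $\max(w_i,w_j)=w$ is the same function for all $i\ne j$. Then $w+\min_iw_i$ is subharmonic.

\item Let $w(u+\ii v)$ be subharmonic near a segment of the line $v=0$. As $v\downarrow0$, we have $w(u\pm\ii v)\to w(u)$ in measure on the segment. Also
\[
\mathcal J_vw(u):=\frac{w(u+\ii v)+w(u-\ii v)-2w(u)}v
\]
converges in measure to the density of the absolutely continuous part of the measure $\Delta w$ restricted to the line.
\end{enumerate}

For (S1) and (S2) see \cite{H,R}. To verify (S4), use the Riesz representation. The first assertion follows from the continuity of translations of $\ln|u-\zeta|$ in $L^1_{\rm loc}(\dd u)$. For $w=(2\pi)^{-1}\ln|z-\zeta|$ we have
\[
\mathcal J_vw(u)=\frac1{2\pi v}\ln\Bigl|1+\frac{v^2}{(u-\zeta)^2}\Bigr| .
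\]
For real $\zeta$ this is a symmetric decreasing approximate identity. For non-real $\zeta$ its $L^1(\dd u)$ norm is uniformly bounded and tends to zero. This proves the second assertion.

\subsection{Pairs of solutions with the same profile}

The \emph{profile} of a realization at scale $N$ is the pair of subharmonic functions
\[
D_N(k)=N^{-1}\ln\|T_N(k)\|\ \text{ on }\C_+,\qquad b_N(P)=N^{-1}\ln|T_N(k)f(P)|\ \text{ on }X^\circ .
\]
We have $|b_N|\le D_N+O(1/N)$ locally. By Lemma \ref{l3}, all profiles together form a precompact set in $L^1_{\rm loc}$. We fix a metric for this topology. Call a side \emph{finite} if $\eta<\infty$ on it.

\begin{lem}\label{l4}
Fix a finite side $\pm$ and $\ell>0$, and let $j=\pm\lceil\ell N\rceil$. With probability one there are numbers $g'_{(N)}$ in the closed unit disc with the following properties. For large $N$, $|g'_{(N)}-g_j|\ge\ee^{-\sqrt N}$. The replacement of $g_j$ by $g'_{(N)}$ changes the profile at scale $N$ by a distance that tends to zero.
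\end{lem}

\begin{proof}
Given $\epsilon>0$, cover the set of all profiles by $n(\epsilon)$ sets of diameter at most $\epsilon$. Fix all coefficients except $g_j$. Call a value $g$ of $g_j$ bad if every $g'$ with $|g'-g|\ge\ee^{-\sqrt N}$ gives a profile at distance greater than $\epsilon$.

Two bad values whose profiles lie in the same set are closer than $\ee^{-\sqrt N}$. So the bad values are covered by $n(\epsilon)$ discs of that radius, and their probability is at most $Cn(\epsilon)\ee^{-2\sqrt N}$. It remains to apply the Borel--Cantelli lemma for $\epsilon=1,\frac12,\frac13,\dots$
\end{proof}

Fix a realization for which Lemma \ref{l2} holds, and for which Lemma \ref{l4} holds for the finite sides and all rational $\ell$. Primes will refer to the modified realizations of Lemma \ref{l4}. From any sequence $N\to\infty$ we can extract a subsequence along which, in $L^1_{\rm loc}$ and almost everywhere,
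\begin{gather*}
D_N,\,D_N'\to D,\qquad b_N,\,b_N'\to b,\qquad N^{-1}\ln\|T_N'T_N^{-1}\|\to2\delta_\ell^\pm,\\
N^{-1}\ln[f(P),f'(P)]\to-2\ell\eta(P)\quad\text{on }X^\circ\cap Y_\pm .
\end{gather*}
The last limit comes from Lemma \ref{l1}. The functions $D$, $b$ and $\delta_\ell^\pm$ are subharmonic and locally bounded, so $b$ extends to $X'$. By Lemma \ref{l3}, $D\le C\Im k$ on bounded sets, and
\begin{equation}\label{far}
b(P_\pm)\le\mp\Im\theta+C\,\frac{\Im k}{|k|^2},\qquad|k|>2R .
\end{equation}
We define
\[
d=\tfrac12(D-b)\ \text{ on }X',\qquad d=0\ \text{ on }Y\setminus X'.
\]
Then $0\le d\le D$. We shall show that $d$ solves the scalar problem and that $D$ is the sum of its values.

For $A\in SL(2,\C)$, let $s_A$ be a unit vector with $|As_A|=\|A\|^{-1}$. The singular value decomposition gives, with absolute constants,
\begin{gather}
|Af|/|f|\asymp\|A\|\,[f,s_A]+\|A\|^{-1},\label{svd1}\\
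\|A'A^{-1}\|\asymp\|A\|\,\|A'\|\,[s_A,s_{A'}]+\|A\|/\|A'\|+\|A'\|/\|A\| .\label{svd2}
\end{gather}
Let $s$ and $s'$ be these vectors for $T_N$ and $T_N'$. By \eqref{svd1}, almost everywhere
\begin{equation}\label{ang}
[f(P),s]+\|T_N\|^{-2}=\ee^{-2Nd(P)+o(N)},
\end{equation}
and the same holds for $f'$, $s'$, $T_N'$. Two fixed independent vectors cannot both approach $s$. So Lemma \ref{l2} and (S2) imply that \emph{at most one point above each $k$ has $d>0$.}

For $L>0$ put
\[
h_L(k)=D(k)-\sum_{P\in X'\text{ above }k}\min\bigl(d(P),L\eta(P)\bigr)\ \ge0 .
\]

\begin{lem}\label{l5}
Away from the branch points, $\delta_\ell^\pm\le h_\ell$. Equality holds at $k$ if $d(P)>\ell\eta(P)$ at some point $P\in X'_\pm$ above $k$.
\end{lem}

\begin{proof}
By \eqref{svd2}, almost everywhere
\[
[s,s']+\|T_N\|^{-2}=\ee^{-2N(D-\delta_\ell^\pm)+o(N)} .
\]
For each $P$ above $k$ we have $[s,s']\le[s,f]+[f,f']+[f',s']$. The middle term is $\ee^{-2N\ell\eta+o(N)}$ on the modified side and zero on the other side. So \eqref{ang} gives $D-\delta_\ell^\pm\ge\min(d(P),\ell\eta(P))$. At most one term in the definition of $h_\ell$ is nonzero, and hence $\delta_\ell^\pm\le h_\ell$.

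If $d(P)>\ell\eta(P)$ on the modified side, the middle term dominates the other two and also $\|T_N\|^{-2}$. The triangle inequality then gives $D-\delta_\ell^\pm=\ell\eta(P)$. By (S2), both statements hold at every point in question.
\end{proof}

\subsection{The boundary of the domain of analyticity}

Let $\Gamma\subset\C_+$ be the projection of the level set $\{\eta=0\}$. Let $E$ consist of the branch points, the projections of the critical points of $\lambda$, and the isolated intersection points of the curves that come from $Y_-$ and $Y_+$. The set $E$ is closed in $\C_+$ and countable, and $\Gamma\setminus E$ is locally an analytic arc.

\begin{lem}\label{l6}
For every $L>0$, the function $h_L$ is subharmonic in $\C_+\setminus E$.
\end{lem}

\begin{proof}
\emph{Step 1: complete sheets.} Take a small disc in $\C_+\setminus E$. Let $P_1,\dots,P_n$ be the sheets of $X'$ that lie above the whole disc, with $\eta$ bounded away from zero. The functions
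\[
w_i=\max\bigl(b(P_i),\,D-2L\eta(P_i)\bigr)=D-2\min(d,L\eta)(P_i)
\]
are subharmonic, and $\max(w_i,w_j)=D$ for $i\ne j$. By (S3), the function
\[
h_L^0=D-\sum_{i=1}^n\min(d,L\eta)(P_i)=\tfrac12\bigl(D+\min_iw_i\bigr)
\]
is subharmonic. For $n=1$ this is obvious, and for $n=0$ we put $h_L^0=D$. Off $\Gamma$ we have $h_L=h_L^0$, so the lemma holds there.

\emph{Step 2: reduction to a density.} Near a point of $\Gamma\setminus E$, choose a conformal coordinate $u+\ii v$ in which $\Gamma=\{v=0\}$. Besides the complete sheets, $X'$ may have \emph{half-sheets} above $v>0$ or above $v<0$. On them $\eta\asymp|v|$. Hence
\[
h_L^0-C_1|v|\le h_L\le h_L^0 .
\]
The function $h_L+C_1|v|$ is subharmonic off the line and upper semicontinuous. It majorizes $h_L^0$ and equals it on the line. So it is subharmonic. Consequently $\Delta h_L$ is a measure that is nonnegative off the line and at least $-2C_1\dd u$ on it. It remains to show that its density on the line is nonnegative almost everywhere.

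\emph{Step 3: comparison with a modified solution.} Choose $v_n\downarrow0$ so that the limits in (S4) hold for almost every $u$ for the countably many functions $D$, $b(P_i)$, $h_L^0$, $h_L+C_1|v|$ and $\delta_\ell^\pm$. Fix such a point $u$. For each half-sheet, take the upper limit of $\min(d/\eta,L)$ at its points above $u\pm\ii v_n$. Let $\omega\in[0,L]$ be the largest of these numbers, and let $\omega=0$ if there are no half-sheets.

If $\omega=0$, then $\mathcal J_{v_n}h_L(u)-\mathcal J_{v_n}h_L^0(u)\to0$, and the density at $u$ is nonnegative.

Let $\omega>0$. Take a half-sheet $P$ on which $\omega$ is attained, and a rational $\ell\in(0,\omega)$. Let $\delta=\delta_\ell^\pm$, where the sign is the side to which $P$ belongs. For infinitely many $n$ we have $d(P)>\ell\eta(P)$ above the corresponding point $u\pm\ii v_n$. At these points $\delta=D-\ell\eta(P)$ by Lemma \ref{l5}, and $d$ vanishes on all complete sheets. Letting $n\to\infty$, we find that $d$ vanishes on the complete sheets above $u$, and that
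\[
\delta(u)=D(u)=h_L(u).
\]
It follows that, for all large $n$, we have $d<\ell\eta$ on the complete sheets above both points $u\pm\ii v_n$. So only the half-sheets contribute to $h_\ell-h_L$ there. By Lemma \ref{l5} and the definition of $\omega$, at both points
\[
\delta\le h_\ell\le h_L+C\bigl(\omega-\ell+o(1)\bigr)v_n .
\]
Hence $\mathcal J_{v_n}h_L(u)\ge\mathcal J_{v_n}\delta(u)-2C(\omega-\ell+o(1))$. The function $\delta$ is subharmonic, so the density of $\Delta h_L$ at $u$ is at least $-2C(\omega-\ell)$. Now let $\ell\uparrow\omega$.
\end{proof}

\subsection{The limit solves the scalar problem}

As $L\to\infty$, the functions $h_L$ decrease to
\[
h=D-\sum_{P\text{ above }k}d(P)\ge0 .
\]
By Lemma \ref{l6} and (S2), $h$ extends from $\C_+\setminus E$ to a subharmonic function on $\C_+$. It tends to zero on $\R$, since $h\le D$. By \eqref{far}, $h\le\frac12(b(P_-)+b(P_+))=O(1/|k|)$ at infinity. The maximum principle gives $h=0$, that is,
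\begin{equation}\label{key}
D(k)=\sum_{P\text{ above }k}d(P),\qquad k\notin E .
\end{equation}
At most one term is nonzero. Therefore $d=\max(-b,0)$ on $X'$, and the set $\{d>0\}$ is open.

Next we prove that $d$ is continuous. Above a point where $D=0$, this follows from $0\le d\le D$ and the upper semicontinuity of $D$. Suppose that $D(k_0)>0$. The open set $\{D<D(k_0)/2\}$ is thin at $k_0$. So there are arbitrarily small circles about $k_0$ that meet neither this set nor $E$; see \cite[Theorem 5.4.2]{R}.

By \eqref{key}, above each point of such a circle there is exactly one point with $d>0$. These points form a closed curve that projects one-to-one onto the circle. The curve bounds an unramified disc in $Y$. On the curve $\eta>0$ and $b\le-D(k_0)/2$, so the same inequalities hold in the disc. Thus near $k_0$ we have $d=D=-b$ on one sheet and $d=0$ on all the others. On that sheet $d$ is harmonic, because both $D$ and $b$ are subharmonic.

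We conclude that $d$ is continuous and that \eqref{key} holds everywhere. On $X'$ we have $D-2d=b$, and on the other components of $X$ we have $D-2d=D$. So conditions (i) and (ii) are satisfied.

\subsection{Behaviour at infinity}\label{sec:inf}

For $|k|>2R$ put $\beta=b(P_+)$ and $H=b(P_+)+b(P_-)$. By \eqref{key}, $H$ is twice the sum of the values of $d$ at the non-principal points. By \eqref{far},
\begin{equation}\label{far2}
0\le H\le C\,\frac{\Im k}{|k|^2},\qquad|\beta+\Im\theta|\le C\,\frac{\Im k}{|k|^2}.
\end{equation}
Where $H>0$ we have $b(P_+)=b(P_-)=H/2$. At such points \eqref{far2} gives
\begin{equation}\label{chan}
|x+4t\Re k|\le C|k|^{-2}.
\end{equation}

\begin{lem}\label{l7}
There is $R_1$ such that $H(k)=0$ whenever $|k|\ge R_1$ and $\Im k\ge2$. It can be chosen uniformly for $\frac12\le|x|+t\le2$, or in any other such range.
\end{lem}

\begin{proof}
Suppose that $H(k_0)>0$, where $|k_0|$ is large and $\Im k_0\ge2$. By \eqref{chan}, $t\ge c/|k_0|$. Divide $H$ and $\beta$ by $t\Im k_0$. Then, in the unit disc about $k_0$, we have $H=O(1/|k_0|)$. In the same disc $\beta$ is within $O(1/|k_0|)$ of a harmonic function whose derivative in $\Re k$ is at most $-2$.

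Let $B_j$ be the disc of radius $r_j=4^{-j}$ about $k_0$, and $S_j=\sup_{B_j}H$. Let $U_j$ be the harmonic extension of $\beta$ from $\partial B_j$. Both $\beta$ and $H-\beta$ are subharmonic, so
\[
\beta\le U_j\le\beta+S_j\quad\text{in }B_j .
\]
In particular, $|\nabla U_{j+1}-\nabla U_j|\le CS_j/r_j$ in $\frac12B_{j+1}$.

Assume that the derivative of $U_j$ in $\Re k$ is at most $-1$ in $\frac12B_j$. Where $H>0$ we have $\beta=H/2$, and hence $0\le U_j\le2S_j$. So the part of $\frac12B_j$ where $H>0$ has area at most $2S_jr_j$. The mean value inequality for $H$ now gives
\[
S_{j+1}/r_{j+1}\le C\,(S_j/r_j)^2 .
\]
Since $S_0=O(1/|k_0|)$, induction shows that the sum of the numbers $S_j/r_j$ is small and that the assumption on the derivative persists. Thus $S_j\to0$, which contradicts $H(k_0)>0$.
\end{proof}

By Lemma \ref{l7} and \eqref{chan}, $H$ vanishes outside a disc, whose radius is locally bounded in $(x,t)$. Outside this disc $\beta=d(P_-)-d(P_+)$, and \eqref{far2} gives condition (iii). So $d$ solves the scalar problem.

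\subsection{End of the proof of Theorem \ref{t1}}

Let $d$ and $\tilde d$ be two solutions of the scalar problem. Put
\[
\varrho(k)=\sum_{P\text{ above }k}|d(P)-\tilde d(P)| .
\]
This function is continuous, vanishes on $\R$, and tends to zero at infinity. Suppose that $\varrho(k_0)>0$. After interchanging the solutions if necessary, $d(P_0)>\tilde d(P_0)$ at some $P_0\in X$ above $k_0$. By (i) and continuity, $P_0$ is not a branch point. On the sheet through $P_0$ we have
\[
\varrho=d+(\tilde D-2\tilde d),
\]
which is subharmonic. The maximum principle gives $\varrho=0$.

So the solution is unique. It is therefore homogeneous of degree one in $(x,t)$, and so is $\cM$. All subsequences have the same limit, and hence $D_N\to D$ and $b_N\to b$ with probability one.

Take $r$ so large that $H=0$ for $|k|\ge r$. For $|k|=r$, by (S1) and \eqref{TM}, the upper limit of $N^{-1}\ln|M_N^{(n)}|$ is at most $(-1)^n(\beta+\Im\theta)$. Apply Fatou's lemma in \eqref{carl} and use \eqref{M}. This gives
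\[
\limsup_{N\to\infty}\,(-1)^nN^{-1}m(Nx,Nt)\le(-1)^n\cM(x,t),\qquad n=1,2 .
\]
Thus, for each $(x,t)$, we have $N^{-1}m(Nx,Nt)\to\cM(x,t)$ with probability one. In particular, $\cM$ is nondecreasing in $x$.

By Fubini's theorem, with probability one this convergence holds for almost every $(x,t)$. By Lemma \ref{l3} it holds in $L^1_{\rm loc}$. It extends to real $N$ by a dilation whose factor tends to one. Differentiating in $x$ and using \eqref{mass}, we obtain Theorem \ref{t1}.\qed

\section{The critical rate of decay}

\subsection{Proof of Theorem \ref{t2}(a)}

The function $D$, extended by zero to the lower half-plane, is continuous and subharmonic. So it belongs to $H^1_{\rm loc}$, and $d$ is admissible. Let $e$ be admissible, and let $\varrho$ be the sum of $|e-d|$ above $k$. Consider separately the cases where $e$ and $d$ are positive on the same sheet and on different sheets. One finds that, almost everywhere,
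\begin{equation}\label{ident}
|\nabla\beta_e|^2-|\nabla\beta_d|^2=|\nabla\varrho|^2-2\sum_{P\text{ above }k}\nabla(e-d)\cdot\nabla(D-2d).
\end{equation}

Suppose first that $e-d$ has bounded support. Since $\Im\theta$ is harmonic, the integral of the left side of \eqref{ident} is $\cE(e)-\cE(d)$. The integral of the last term, with its sign, is nonnegative. Indeed, $(e-d)_+$ is tested against a subharmonic function, while $(e-d)_-$ is supported where $D-2d=-d$ is harmonic. (The truncations $((e-d)_\pm-\epsilon)_+$ have compact supports and justify the integration by parts.) Hence
\[
\cE(e)-\cE(d)\ge\iint_{\C_+}|\nabla\varrho|^2 .
\]

Outside a large disc, an admissible function is determined by $\beta_e$, which may be modified freely there. So for general $e$ with $\cE(e)<\infty$ we may cut off $\beta_e-\beta_d$ at infinity. By Hardy's inequality, the cut-off functions converge in the Dirichlet norm. Thus the last inequality holds for all $e$, and $d$ is the unique minimizer.

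Let $w=\beta_d+\Im\theta$. Let $\chi\in C_0^\infty$ equal one on a disc that is so large that $w$ is harmonic, and $d$ is carried by the principal points, near its boundary and outside it. For $x'$ near $x$, keep $d$ in this disc and put $\beta_e=\beta_d-(x'-x)(1-\chi)\Im k$ outside. This function is admissible for $(x',t)$, and its energy is the Dirichlet integral of $w+(x'-x)\chi\Im k$. Green's formula and \eqref{M} give $\iint\nabla w\cdot\nabla(\chi\Im k)=\pi\cM/2$. Therefore
\[
\cE_\kappa(x',t)\le\cE_\kappa(x,t)+\pi\cM(x,t)(x'-x)+C(x'-x)^2,
\]
with $C$ locally uniform. Interchange $x$ and $x'$ and recall that $\cM$ is nondecreasing. It follows that $\cM$ is locally Lipschitz and that $\partial_x\cE_\kappa=\pi\cM$.\qed

\subsection{Proof of Theorem \ref{t2}(b) and (c)}

The function $d_\kappa$ is admissible for infinite rates. By part (a), $\cE_\kappa\ge\cE_\infty$, with equality exactly when $d_\kappa=d_\infty$. By uniqueness, this happens exactly when the open set $\{d_\infty>0\}$ lies in $X$. That is the condition $\kappa_\pm\ge\kappa_c^\pm$. By Lemma \ref{l7} and homogeneity, the points where $d_\infty>0$ and $\lambda<0$ lie above the fixed set $\{|k|\le R_1\}\cup\{\Im k\le2\}$. There $\lambda$ is bounded. This proves (b).

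Let $q_+\equiv0$, and let the line $\Re k=-x/4t$ lie to the left of $\Sigma$. Put $d=(-\Im\theta)_+$ on the sheet $\lambda>0$ of $Y_-$, put $d=(\Im\theta)_+$ on $Y_+$, and let $d=0$ elsewhere. This solves the scalar problem, so $\cE_\kappa=0$ for large $x/t$. Hence
\[
\cE_\kappa(x,t)=\pi\int_x^\infty(y-x)\,\cI_\kappa(y/t)\,\dd y ,
\]
and the first assertion of (c) follows from (b).

Suppose now that $\kappa_*=0$. We show that $\tilde\lambda=0$ above $\Sigma$. Let $\beta_t=\beta_{d_\infty}$ at $(x,t)=(-1,t)$, and regard $|\lambda|$ as a function of $k$. By assumption, $d_\infty$ vanishes on $Y_-\cap\{\lambda\le0\}$. By (ii), $\beta_t$ is then subharmonic in $\C_+$, harmonic off $\Sigma$, and nonpositive on $\Sigma$. It vanishes on the support of $\Delta\beta_t$.

The function $\beta_t-|\lambda|+t\Im2k^2$ vanishes on $\R$ and at infinity. It is harmonic off $\Sigma$ and superharmonic off the support of $\Delta\beta_t$. The maximum and minimum principles give
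\begin{equation}\label{small}
\bigl|\beta_t-|\lambda|+t\Im2k^2\bigr|\le Ct .
\end{equation}
Near a regular point of $\Sigma$, choose a conformal coordinate $u+\ii v$ with $|\lambda|=|v|$ in a disc of radius $r$. There $\beta_t\ge|v|-C't$. For small $t$, the subharmonic function
\[
\tfrac12|v|+C't\,(v^2-u^2)/r^2
\]
is at most $\beta_t$ on the boundary of the disc and on the support of $\Delta\beta_t$. So it is at most $\beta_t$ in the whole disc. Moving the centre along the arc, we see that $\beta_t=0$ on the arc and $\beta_t>0$ on both sides of it, in a neighbourhood independent of $t$.

On $Y_-$ above this neighbourhood, $D-2d=-\operatorname{sgn}(\lambda)\beta_t$. This function is subharmonic on both sheets and changes sign when they are interchanged. So it is harmonic.

By \eqref{small}, the functions $t^{-1}(\lambda-\operatorname{sgn}(\lambda)\beta_t)$ therefore converge, along a sequence $t\to0$, to a harmonic function on $Y_-$ minus finitely many points. The limit vanishes above $\R$ and above $\Sigma$, apart from those points, and it differs from $\tilde\lambda$ by a bounded function. Hence it equals $\tilde\lambda$. So $\tilde\lambda=0$ above $\Sigma$, and $q_-$ is not linearly unstable.\qed

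\subsection{The plane wave: proof of Theorem \ref{t3}}

Here $\lambda=\Im p$, where $p=\sqrt{k^2+B^2}$, and $\Sigma=(0,\ii B]$. Let $G=(x+2tk)p$ and $s=-x/2t>2\sqrt2B$. Take the branch $p\sim k$ with the cut $\Sigma$.

For $\Re k\le0$ and $\Im k>0$, the function $\Im G$ vanishes only at $\ii B$. In the open first quadrant, $a=\Re k$ and $v=\Im p$ are coordinates, each ranging over $(0,\infty)$. A direct computation shows that $\Im G=0$ there if and only if
\[
v^2=\frac{B^2a}{s-2a}-a^2 .
\]
This gives an arc $\gamma_1$ from $\ii B$ to $a_-$, on which $0<a<a_-$. It also gives an unbounded curve $\gamma_2$ starting at $a_+$, on which $a_+<a<s/2$.

Let $\tilde p$ be the branch with the cut $\gamma_1$, and $\tilde G=(x+2tk)\tilde p$. Then $\Im\tilde G<0$ to the left of $\gamma_2$ (off $\gamma_1$), and $\Im\tilde G>0$ to the right of $\gamma_2$. Define $d$ as follows:
\begin{itemize}
\item $d=-\Im\tilde G$ at the points $(k,\tilde p)\in Y_-$ to the left of $\gamma_2$;
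\item $d=\Im\tilde G$ on the sheet $\lambda>0$ of $Y_+$ to the right of $\gamma_2$;
\item $d=0$ elsewhere.
\end{itemize}
Then $D=|\Im G|$. Near each point of $Y$, the function $D-2d$ equals either $D$ or a branch of $\Im G$. So $d=d_\infty$, and \eqref{M} gives $\cM=B^2x$.

The points with $d>0$ and $\lambda<0$ are those of $Y_-$ above the region between $\Sigma$ and $\gamma_1$, where $\lambda=-v$. The maximum of $v$ over this region is attained on $\gamma_1$. This proves \eqref{kc} and $\kappa_c^+=0$.

The right side of \eqref{kc} is strictly decreasing in $s$, and it is asymptotic to $B^2/s$ as $s\to\infty$. At its maximum, $z=s-2a$ solves $z^3-sz^2+sB^2=0$. For $s=2\sqrt2B$ the relevant root is $z=(\sqrt2+\sqrt{10})B/2$, which gives $4v^2=(5\sqrt5-11)B^2$.

Let $0<\kappa_-<\kappa_0$. By Theorem \ref{t2}(b), the difference $\cE_\kappa-\cE_\infty$ vanishes for $\xi\le-V$ and is positive for $-V<\xi<-4\sqrt2B$. By Theorem \ref{t2}(a), it is continuously differentiable, and its second derivative in $x$ is $\pi(\cI_\kappa-B^2)$ in this sector. This proves the first assertion.

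Finally, let $\kappa_-=0$, $q_+\equiv0$ and $x<0$. The function $\beta=-x\Im p-t\Im2k^2$ is subharmonic in $\C_+$, harmonic off $\Sigma$, and zero on $\Sigma$. So the scalar problem is solved by $d=\beta_+$ on the sheet $\lambda>0$ of $Y_-$ and $d=(-\beta)_+$ on $Y_+$. Hence $\cM=B^2x$. For $x>0$, the solution found in the proof of Theorem \ref{t2}(c) gives $\cM=0$.\qed

\end{document}
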